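\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\epsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\TAP}{TAP}

\begin{document}
\title[Power-Law Ultrametricity]{Power-Law Ultrametricity and the Cost of its Violation in the Sherrington--Kirkpatrick Model}
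\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{spin glasses, ultrametricity, coupled replicas, large deviations}

\begin{abstract}
We study the free energy cost of a non-ultrametric triple of replicas in the unperturbed Sherrington--Kirkpatrick model, at zero field and any $\beta>1$. When the overlaps $q_1\ge q_2\ge q_3$ lie in the interior of the support of the Parisi measure, we show that a small violation has cost of exact order $(q_2-q_3)^2(q_1-q_3)$. For arbitrary overlaps, the cost is at least a fixed power of the violation. This proves the Strong Ultrametricity conjecture for this model, with a power-law rate. It also shows that the absolute overlap is within $N^{-\vartheta}$ of an exact tree, for some $\vartheta>0$, outside a set of pairs of stretched exponentially small mass.
\end{abstract}
\maketitle

\section{Introduction}

A central prediction of Parisi's theory is that the equilibrium states of the Sherrington--Kirkpatrick (SK) model form a tree: among the three overlaps of three replicas, the two smallest should agree \cite{MPSTV}. Panchenko proved this in the thermodynamic limit under the Ghirlanda--Guerra identities \cite{PanUlt}. Aronow and Lopatto recently obtained these identities, and the limiting overlap structure, for the SK model with no perturbation \cite{AL1}.

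These are statements about limits. Jagannath \cite{Jag} showed that the identities also yield a hierarchy of clusters at large finite $N$, and Chatterjee and Sloman \cite{CS} derived such a hierarchy from ultrametricity alone. Neither construction comes with an unconditional rate. The quantitative theorem of \cite{Jag} assumes a rate $D(N)$ for certain overlap probabilities, and its errors are then powers of $1/\log\log\log(1/D(N))$. That paper names Talagrand's Strong Ultrametricity conjecture (see \cite[Chapter 15]{Tal}) as the obstacle to finding $D(N)$, and suggests that the truth is a power law. We are thus led to ask:
\begin{quote}
``How much does it cost to violate ultrametricity by a given amount?''
\end{quote}

Franz, Parisi and Virasoro \cite{FPV} argued, by a replica computation near the critical temperature, that the cost is proportional to $N$. The finite-size predictions drawn from such computations are discussed in \cite{MPR}. On the rigorous side, Panchenko and Talagrand \cite{PT} explored interpolation bounds for coupled spherical replicas, and Panchenko \cite{PanVec} gave a variational formula for the cost. It is not apparent from this formula that the cost is positive.

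We find the order of the cost in the interior of the support of the Parisi measure, and bound it below by a power of the violation everywhere. Section \ref{sec:app} gives two applications at finite $N$: strong ultrametricity with a rate, and a hierarchy of clusters with power-law precision.

\subsection{The Cost of a Triangle}
Fix $\beta>1$ and let $\Sigma_N=\{-1,1\}^N$. For independent standard Gaussians $g_{ij}$, set
\[
H_N(\sigma)=\frac{\beta}{\sqrt{2N}}\sum_{i,j\le N}g_{ij}\sigma_i\sigma_j,\qquad G_N(\sigma)=\frac{e^{H_N(\sigma)}}{Z_N},\qquad P=\lim_{N}\frac1N\E\log Z_N .
\]
On $\R^N$ we use the normalized inner product $x\cdot y=N^{-1}\sum x_iy_i$. The overlap matrix of $n$ replicas is $R=(\sigma^a\cdot\sigma^b)$, and $\|\cdot\|$ denotes the largest absolute entry of a matrix.

\begin{defn}
Let $Q$ lie in the convex hull of $\{ss^{\mathsf T}:s\in\{-1,1\}^n\}$. Let $Z_N(Q,\rho)$ be the sum of $\exp\sum_{a\le n}H_N(\sigma^a)$ over the $n$-tuples with $\|R-Q\|\le\rho$. The \emph{cost} of $Q$ is
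\[
I(Q)=nP-\lim_{\rho\downarrow0}\liminf_{N\to\infty}\frac1N\E\log Z_N(Q,\rho).
\]
Outside the convex hull we put $I=\infty$.
\end{defn}

Thus $n$ replicas have overlaps near $Q$ with Gibbs probability roughly $e^{-NI(Q)}$. By \cite{PanVec}, the value is unchanged if $\liminf$ is replaced by $\limsup$. The cost is invariant under relabeling replicas and under the flips $\sigma^a\mapsto-\sigma^a$, so ultrametricity must be understood modulo these flips.

\begin{defn}
A \emph{triangle} is a symmetric $3\times3$ matrix with unit diagonal. Relabeling and flipping bring any triangle into \emph{standard position}, $Q_{12}\ge Q_{13}\ge|Q_{23}|$. Its \emph{defect} and \emph{spread} are then
\[
\delta(Q)=Q_{13}-Q_{23},\qquad T(Q)=Q_{12}-Q_{23}.
\]
\end{defn}

The defect vanishes exactly when the absolute overlaps are ultrametric and $Q_{12}Q_{13}Q_{23}\ge0$.

\subsection{Statement of main results}
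By a theorem of Lopatto \cite{L1}, the support of the Parisi measure is an interval $[0,q_*]$ with $0<q_*<1$.

\begin{thm}\label{thm:global}
There is a numerical constant $K$ such that, for every $\beta>1$ and some $c=c(\beta)>0$, every triangle satisfies
\[
I(Q)\ge c\,\delta(Q)^K .
\]
\end{thm}

The proof gives $K=4400$, which we have not tried to reduce. Away from the ends of the support we find the true exponents.

\begin{thm}\label{thm:sharp}
For every $\beta>1$ and $\eps>0$ there are $c,C,\delta_0>0$ with the following property. Let $Q$ be a triangle in standard position with off-diagonal entries in $[\eps,q_*-\eps]$. Then
\[
I(Q)\ge c\,\delta(Q)^2\,T(Q).
\]
If moreover $\delta(Q)\le\delta_0$, then
\[
I(Q)\le C\,\delta(Q)^2\,T(Q).
\]
\end{thm}

In this range, then, the cheapest violations of size $\delta$ are nearly equilateral, and their cost is of order $\delta^3$. At a fixed positive spread the cost is of order $\delta^2$.

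Besides published results, the proofs use two recent preprints: \cite{L1} for the Parisi measure, and \cite{AL2} for a rate in the Parisi formula. What we take from them is stated in Section \ref{sec:parisi} and the Appendix.

\section{Applications to the Gibbs Measure at Finite $N$}\label{sec:app}

\subsection{The Strong Ultrametricity Conjecture}
This conjecture asserts that a violation of fixed size has exponentially small probability. We prove it, and we allow the size to decay like a power of $N$.

\begin{cor}\label{cor:strong}
For every $\beta>1$ there are $c,C>0$ such that, for all $N$ and all $t\in(0,1]$,
\[
\E G_N^{\otimes3}\big(\delta(R)\ge t\big)\le CN^3e^{-cNt^{2K}}.
\]
With constants depending also on $\eps>0$,
\[
\E G_N^{\otimes3}\big(\delta(R)^2T(R)\ge t,\ \ \eps\le|R_{ab}|\le q_*-\eps\text{ for }a\ne b\big)\le CN^3e^{-cNt^2}.
\]
\end{cor}

Up to logarithms, the defect in the interior is therefore at most $N^{-1/6}$, and at most $N^{-1/4}$ when the spread is of order one.

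\subsection{A Tree of Clusters}
Call a symmetric function $U:\Sigma_N^2\to[0,1]$ a \emph{tree overlap} if $U(\sigma,\sigma)=1$ and $U(\sigma,\sigma'')\ge U(\sigma,\sigma')\wedge U(\sigma',\sigma'')$ for all $\sigma,\sigma',\sigma''$. The relations $\{U\ge q\}$, $q\in[0,1]$, then define nested partitions of $\Sigma_N$.

\begin{cor}\label{cor:tree}
Let $\vartheta=1/(7K)$. For every $\beta>1$ there are tree overlaps $U_N$, depending on the disorder, such that
\[
\E G_N^{\otimes2}\Big(\big||R_{12}|-U_N(\sigma^1,\sigma^2)\big|>N^{-\vartheta}\Big)\le C\exp(-N^{\vartheta}).
\]
\end{cor}

This gives the hierarchical clustering of \cite{Jag} for the absolute overlap, at all levels simultaneously. We do not obtain a rate for the convergence of the cluster weights to a Ruelle cascade, and we do not claim that the exponents of $N$ in this section are optimal.

\subsection{Organization of the Paper}
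Section \ref{sec:prelim} collects the tools and outlines the argument. Section \ref{sec:small} treats small violations. Section \ref{sec:large} proves Theorem \ref{thm:global}, and Section \ref{sec:upper} completes Theorem \ref{thm:sharp}. The corollaries are proved in Section \ref{sec:finite}. The Appendix shows that the Parisi measure has a positive density.

\section{Preliminaries}\label{sec:prelim}
Constants $c,C$ may change from line to line. They depend only on $\beta$, and on $\eps$ when overlaps are restricted to $[\eps,q_*-\eps]$. For matrices we write $\ip{A,A'}=\sum A_{ab}A'_{ab}$.

\subsection{The Parisi measure}\label{sec:parisi}
We identify a probability measure on $[0,1]$ with its distribution function $\zeta$. Let $\Phi_\zeta$ solve
\[
\partial_s\Phi_\zeta+\frac{\beta^2}2\big(\partial_x^2\Phi_\zeta+\zeta(s)(\partial_x\Phi_\zeta)^2\big)=0,\qquad\Phi_\zeta(1,x)=\log2\cosh x,
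\]
and let $\cP(\zeta)=\Phi_\zeta(0,0)-\frac{\beta^2}2\int_0^1s\zeta(s)\,ds$. The Parisi formula states that $P=\min\cP$. The minimizer $\alpha$ is unique, and
\begin{equation}\label{eq:control}
\Phi_\zeta(r,x)=\sup_v\E\Big[\log2\cosh\Big(x+\beta^2\int_r^1\zeta v\,ds+\beta(B_1-B_r)\Big)-\frac{\beta^2}2\int_r^1\zeta v^2\,ds\Big],
\end{equation}
where $B$ is a Brownian motion and $v$ ranges over bounded adapted processes \cite{AC}. Spatial derivatives of positive order are bounded uniformly in $\zeta$ and are Lipschitz in $\zeta\in L^1$.

Write $\Phi=\Phi_\alpha$, and define the \emph{Parisi diffusion} by $dX=\beta^2\alpha\Phi_x(s,X)\,ds+\beta\,dB$, $X_0=0$. Put
\[
M_s=\Phi_x(s,X_s),\qquad D_s=\Phi_{xx}(s,X_s)\in(0,1],\qquad\gamma(s)=\E M_s^2 .
\]
The control $v=M$ is optimal for $\alpha$, and
\begin{equation}\label{eq:ito}
dM=\beta D\,dB,\qquad dD=-\beta^2\alpha D^2\,ds+\beta\Phi_{xxx}\,dB .
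\end{equation}

\begin{fact}\label{fact:parisi}
Let $\beta>1$.
\begin{enumerate}
\item \cite[Theorem 1.1]{L1} The Parisi measure has support $[0,q_*]$. It consists of an atom at $q_*$ and a density in $C^\infty([0,q_*])$.
\item \cite[Section 1.1, (S4)]{L1} For $s>0$, the density of $X_s$ is $e^{\alpha(s)\Phi(s,x)-V(s,x)}$ with $V(s,\cdot)$ even and convex.
\item \cite[Theorem 1.1]{AL2} We have $\E\log Z_N\ge NP-C\sqrt N$.
\end{enumerate}
\end{fact}

In the Appendix we deduce from \cite{L1} that
\begin{equation}\label{eq:density}
\alpha'\ge c\quad\text{on }[0,q_*).
\end{equation}
Optimality of $\alpha$ gives $\gamma(s)=s$ on the support. Differentiating by means of \eqref{eq:ito}, we get
\begin{equation}\label{eq:marginal}
\gamma(s)=s,\qquad\beta^2\E D_s^2=1,\qquad\E\Phi_{xxx}(s,X_s)^2=2\alpha(s-)\E D_s^3\qquad(0<s\le q_*).
\end{equation}

\begin{lem}\label{lem:gamma}
For $s\in[q_*,1]$ we have $s-\gamma(s)\ge c(s-q_*)^2$. In particular, $(\zeta(s)-\alpha(s))(\gamma(s)-s)\ge0$ for every $\zeta$ and every $s$.
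\end{lem}
\begin{proof}
For $s>q_*$ we have $\alpha=1$ and $D=\sech^2X$, so $\gamma''=\beta^4\E[4D^2-6D^3]$. Both $\sech^2x$ and $e^{-V}$ decrease in $|x|$. Chebyshev's association inequality gives
\[
\frac{\E D^3}{\E D^2}=\frac{\int\sech^5x\;e^{-V}dx}{\int\sech^3x\;e^{-V}dx}\ge\frac{\int\sech^5x\,dx}{\int\sech^3x\,dx}=\frac34 .
\]
Hence $\gamma''\le-c$, while $\gamma(q_*)=q_*$ and $\gamma'(q_*)=1$.
\end{proof}

\subsection{Coupled replicas}
The cost is lower semicontinuous and does not increase when replicas are deleted. The Guerra--Toninelli interpolation \cite{GT} gives $\E\log Z_{kN}(Q,0)\ge k\,\E\log Z_N(Q,0)$, since all blocks have the same constrained overlaps. Hence $\E\log Z_N(Q,0)\le N(nP-I(Q))$. By Fact \ref{fact:parisi}(3) and Gaussian concentration,
\begin{equation}\label{eq:ld}
\mathbb P\Big(G_N^{\otimes n}(R=Q)\ge e^{-N(I(Q)-t)}\Big)\le C_ne^{-c_nNt^2}
\end{equation}
for each $t>0$ and each of the polynomially many values $Q$ of $R$. This has the following consequence.
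\begin{itemize}
\item[(LD)] Let $F$ be closed. Suppose that, along a subsequence, $G_N^{\otimes n}(R\in F)\ge e^{-N(a+o(1))}$ with probability bounded away from zero. Then $F$ contains a matrix of cost at most $a$.
\end{itemize}

Lower bounds on $I$ come from the Guerra--Talagrand bound. A \emph{trial} for $Q$ consists of a Lipschitz path of symmetric matrices $\pi(t)$, $0\le t\le t_*$, from $0$ to $Q$ with $\dot\pi\succeq0$, a nondecreasing function $m(t)\in[0,1]$, and a symmetric matrix $\Lambda$. Let $\Psi$ solve
\[
\partial_t\Psi+\frac{\beta^2}2\ip{\dot\pi,\nabla^2\Psi+m\nabla\Psi\nabla\Psi^{\mathsf T}}=0,\qquad
\Psi(t_*,x)=\log\sum_{s\in\{\pm1\}^n}e^{s^{\mathsf T}x+\ip{\Lambda,ss^{\mathsf T}-Q}} .
\]
The \emph{value} of the trial is $\cV=\Psi(0,0)-\frac{\beta^2}2\int m\ip{\dot\pi,\pi}\,dt$. We call the subtracted term the \emph{correction}. Unless stated otherwise, $\Lambda=0$.

\begin{fact}[\cite{PanVec}]\label{fact:GT}
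Every trial for $Q$ satisfies $I(Q)\ge nP-\cV$.
\end{fact}

This is stated in \cite{PanVec} for step functions $m$, and the general case follows by continuity. As in one dimension, spatial derivatives of $\Psi$ of positive order are bounded uniformly over trials. A stretch of time on which $m$ is constant and $\pi$ increases by $\Delta$ acts on $\Psi$ by
\[
\cT_{m,\Delta}\Psi=\frac1m\log\Big(e^{\frac{\beta^2}2\ip{\Delta,\nabla^2}}e^{m\Psi}\Big).
\]
The derivative of this function in $\Delta$ is obtained by applying $\Psi\mapsto\frac{\beta^2}2(\nabla^2\Psi+m\nabla\Psi\nabla\Psi^{\mathsf T})$ to it. Thus $\cV$ is smooth in $\Delta\succeq0$, with uniformly bounded derivatives.

Along the diffusion $dx=\beta^2m\dot\pi\nabla\Psi\,dt+\beta\dot\pi^{1/2}dB$, the matrix $\nabla^2\Psi+m\nabla\Psi\nabla\Psi^{\mathsf T}$ has drift $\nabla\Psi\nabla\Psi^{\mathsf T}dm$. Suppose that we vary the increments of some constant stretches, keeping their sum fixed, and let $\pi_1$ be the resulting change in $\pi$. The first variation of $\cV$ is then
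\begin{equation}\label{eq:first}
-\frac{\beta^2}2\int\ip{\pi_1,\ \E\nabla\Psi\nabla\Psi^{\mathsf T}-\pi}\,dm .
\end{equation}

We will perturb the following \emph{tree trial} for the triangle $(Q_{12},Q_{13},Q_{23})=(p,q,q)$, where $q\le p$. Let $\one=(1,1,1)$ and $w=(1,1,0)$. The tree has five edges, each with a direction $v$ and a range of levels $s$:
\[
\one\text{ on }[0,q],\qquad w\text{ on }[q,p],\qquad e_3\text{ on }[q,1],\qquad e_1\text{ and }e_2\text{ on }[p,1].
\]
We call the first two the \emph{trunk} and the \emph{pair edge}. An edge contributes increments $vv^{\mathsf T}ds$ with parameter $m=\zeta(s)/|v|^2$, and all increments are arranged in order of increasing $m$. On the subspace where replicas that have not yet separated have equal coordinates, $\Psi=\sum_a\Phi_\zeta(\pi_{aa},x_a)$. The value is therefore $3\cP(\zeta)$. The associated diffusion is the scalar one, branching along the tree. Hence $\E\,\partial_a\Psi\partial_b\Psi=\gamma_\zeta(\pi_{ab})$, where $\gamma_\zeta$ is defined like $\gamma$ with $\zeta$ in place of $\alpha$.

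\subsection{Outline of Proofs of Main Results}
We first deform the tree trial so that it ends at a triangle with small defect. Replica 1 is allowed to run ahead of replica 2 at the end of the trunk. After the branching, we undo this lead and correlate their difference with replica 3. The interaction of these moves lowers the value below $3P$. For a nearly equilateral triangle the gain is of third order, and \eqref{eq:marginal} reduces it to an explicit cubic polynomial.

We do not construct a trial for a large defect. Instead we show that any replica in a cheap configuration can be given relatives at a dense set of overlaps, at little extra cost. The overlap of these relatives with any other replica varies almost continuously. Since small defects are already excluded, it is almost constant down to the branching level. This forces the original triangle to be almost ultrametric.

Finally, the upper bound on the cost comes from three correlated runs of an incremental message passing scheme.

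\section{Small Violations}\label{sec:small}
Throughout this section
\[
Q_{12}=p=q+\tau,\qquad Q_{13}=q+\delta/2,\qquad Q_{23}=q-\delta/2 .
\]
Let $u=(1,-1,0)$ and write $[v]=uv^{\mathsf T}+vu^{\mathsf T}$. Then $Q$ is the triangle $(p,q,q)$ plus $\frac\delta2[e_3]$, and $[\one]=[w]+[e_3]$.

\subsection{Triangles with two separated levels}
\begin{prop}\label{prop:generic}
If $q,\tau>0$, $p\le q_*$ and $0<\delta\le c(q^2\tau)^3$, then $I(Q)\ge c(q^2\tau)^2\delta^2$.
\end{prop}
\begin{proof}
Let $\rho=c_1q^2\tau$ for a small constant $c_1$. Define $b,\kappa,h,a$ by
\[
b+\kappa=\delta/2,\qquad\kappa=\rho b,\qquad h=2b/\rho,\qquad a=\alpha(q).
\]
By the hypothesis we may assume that $h<q\wedge\tau$. Let $\zeta$ equal $a$ on $[q-h,q+h)$ and $\alpha$ elsewhere. Then $\|\zeta-\alpha\|_{L^1}\le Ch^2$, so $\gamma_\zeta(s)=s+O(h^2)$ on $[0,q_*]$. The same holds along the segment from $\alpha$ to $\zeta$. The gradient of $\cP$ is $\frac{\beta^2}2(\gamma_\zeta(s)-s)$, so $\cP(\zeta)=P+O(h^4)$.

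The tree trial for $\zeta$ has constant stretches with parameters $a/3$, $a/2$, $1$ and increments $h\one\one^{\mathsf T}$, $hww^{\mathsf T}$, $(1-q_*)\Id$. The first two are adjacent. Add to these three increments, respectively,
\[
b[\one]+\kappa\,\Id,\qquad[\kappa e_3-bw]+3\kappa\,\Id,\qquad-4\kappa\,\Id .
\]
They remain positive semidefinite, because $hvv^{\mathsf T}\pm b[v]\succeq-\frac{b^2}huu^{\mathsf T}\succeq-\kappa\,\Id$ and $[e_3]\succeq-2\,\Id$. The additions sum to $\frac\delta2[e_3]$, so we have a trial for $Q$.

Expand its value to second order in the additions, with remainder $O(b^3)$. Under exchange of replicas 1 and 2, the bracketed terms are odd and the multiples of $\Id$ are even. Thus the odd terms contribute nothing at first order, and there is no mixed term at second order. By \eqref{eq:first}, the even terms contribute $O(\kappa h^2+\kappa^2)$. It remains to compute the quadratic form in the odd terms. In this computation $\Phi,X,D$ refer to $\zeta$.

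Let $W$ be the function $\Psi$ of the tree trial at the end of the trunk. Write $x=z+yu$ with $z_1=z_2$. Then
\[
W=W_0(z)+y^2f(z_1)+O(y^4),\qquad W_0=2\Phi(q,z_1)+\Phi(q,z_3),\qquad f(z_1)=\E[D_p\mid X_q=z_1].
\]
To see this, expand $\Phi(p,\cdot+y)+\Phi(p,\cdot-y)$ and propagate the term in $y^2$ linearly along the pair edge. Operators $\cT_{m,\cdot}$ with the same $m$ commute. So, as far as Taylor coefficients are concerned, the odd terms replace $W$ by
\[
\cT_{a/3,\,b[\one]}\,\cT_{a/2,\,[\kappa e_3-bw]}\,W .
\]
Give each of $y,b,\kappa$ degree one. On terms of degree two, $\cT_{m,[v]}$ acts as $\exp(\beta^2\partial_yJ)$, where $J=\partial_v+m\,\partial_vW_0$. Call the two resulting operators $J_1$ and $J_2$. At $y=0$, the change in $W$ is $\beta^4(J_1^2+2J_1J_2+J_2^2)f$.

Let $\mu=\Phi_x(q,\cdot)$, and let $L=\partial+a\mu$ act on functions of one variable. On the diagonal $z_1=z_3$ we have $J_1=bL$, while $J_2=-bL_{z_1}+\kappa(\partial_{z_3}+\frac a2\mu(z_3))$. On the diagonal, therefore,
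\[
J_1^2f=b^2L^2f,\quad 2J_1J_2f=-2b^2L^2f+ab\kappa L(\mu f),\quad J_2^2f=b^2L^2f-ab\kappa\,\mu Lf+O(\kappa^2).
\]
The sum is $ab\kappa\,\mu'f+O(\kappa^2)$. The trunk averages this over $X_q$, so the contribution to $\Psi(0,0)$ is $\beta^4ab\kappa\,\E[D_qD_p]+O(\kappa^2)$.

The correction equals $\frac{\beta^2}4(\ip{Q,Q}-\int\ip{\pi,\pi}dm)$. Since $\ip{[\one],[\one]}=12$ and $\ip{[e_3],[e_3]}=4$, its quadratic part in the odd terms is
\[
\frac{\beta^2}4\Big(\frac a2\cdot4(b+\kappa)^2-\frac a6\cdot12b^2\Big)=\beta^2ab\kappa+O(\kappa^2).
\]
Replacing $\zeta$ by $\alpha$ changes $\E[D_qD_p]$ by $O(h^2)$. Altogether,
\[
\cV-3P\le-\beta^2ab\kappa\big(1-\beta^2\E[D_qD_p]\big)+C(\kappa^2+h^4+b^3).
\]
By \eqref{eq:ito} and \eqref{eq:marginal}, we have $1-\beta^2\E[D_qD_p]=\beta^4\int_q^p\alpha\,\E[D_qD_s^2]\,ds\ge ca\tau$. Also $a\ge cq$ by \eqref{eq:density}. Thus
\[
\cV-3P\le b^2\big(-cq^2\tau\rho+C\rho^2+Cb^2\rho^{-4}+Cb\big).
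\]
Choose $c_1$ small, and then the constant in the hypothesis so that $b/\rho^3$ is small. The right side is at most $-c\rho^2b^2$, and Fact \ref{fact:GT} applies.
\end{proof}

\subsection{Nearly equilateral triangles}
\begin{prop}\label{prop:equi}
For each $\eps>0$ there are $\tau_0,c>0$ such that $I(Q)\ge c\tau\delta^2$ whenever $q\in[\eps,q_*-\eps]$, $\tau\le\tau_0$ and $0<\delta\le2\tau$.
\end{prop}
\begin{proof}
\emph{Step 1: the trial.} Put $h=4\tau$, $\kappa=\delta/4$ and $\eta=\kappa/h\le1/8$. For small $\tau_0$ we have $\alpha(p)/2<\alpha(q)$. The tree trial for $\alpha$ then contains four consecutive stretches:
\begin{enumerate}
\item the levels $[q-h,q]$ of the trunk;
\item the pair edge;
\item the levels $[q,p]$ of replica 3;
\item the levels $[p,p+h]$ of all three replicas, with $\dot\pi=\Id$.
\end{enumerate}
They fill a time interval $[t_0,t_1]$ of length $10\tau$. Keep $m$, but replace $\dot\pi$ on the first and fourth stretches by
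\[
(\one+\eta u)(\one+\eta u)^{\mathsf T}\qquad\text{and}\qquad\Id+\eta[e_3-w]-\eta^2uu^{\mathsf T}.
\]
Both matrices are positive semidefinite, and the endpoint moves by $2\kappa[e_3]$. This is a trial for $Q$. Write its value as $3P+\mathcal G(\eta,\tau)$.

Rescale each stretch to unit length. Since $\alpha$ is smooth near $q$, the coefficients and the data at both ends of $[t_0,t_1]$ are smooth in $(\eta,\tau)$, up to $\tau=0$. Derivatives of $\Psi$ in these parameters solve linear equations with bounded smooth coefficients. Hence $\mathcal G$ is smooth on $[-\frac18,\frac18]\times[0,\tau_0]$, uniformly in $q$. It is even in $\eta$ and vanishes at $\eta=0$. We will show that
\begin{equation}\label{eq:cubic}
\mathcal G=\tfrac12\beta^6\alpha(q)^2\,\E[D_q^3]\,S+O(\tau^4),\qquad S\le-3\tau\kappa^2,
\end{equation}
where $S/\tau^3$ depends only on $\eta$. The error is then a Taylor remainder in $\tau$. It is even in $\eta$ and vanishes at $\eta=0$, so it is $O(\tau^4\eta^2)=O(\tau^2\kappa^2)$. The proposition follows for small $\tau_0$.

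\emph{Step 2: an approximate solution.} Let $\bar m$ equal $\frac13,\frac12,1,1$ on the four stretches, and set
\[
\Theta(t)=\int_t^{t_1}\big(m\dot\pi-\diag(\alpha(\pi_{aa})\dot\pi_{aa})\big),\qquad
\bar\Theta(t)=\int_t^{t_1}\big(\bar m\dot\pi-\diag(\dot\pi_{aa})\big).
\]
Then $\Theta=\alpha(q)\bar\Theta+O(\tau^2)=O(\tau)$. The four stretches contribute $-h(\eta u+\eta^2w)$, $0$, $0$ and $h(\eta u+\eta^2w)$ to $\bar\Theta(t_0)\one$. Hence
\begin{equation}\label{eq:kernel}
\bar\Theta(t_0)\one=0,\qquad\Theta(t_0)\one=O(\tau^2).
\end{equation}
In this step and the next, let $M_a=\Phi_x(\pi_{aa},y_a)$, $D_a=\Phi_{xx}(\pi_{aa},y_a)$ and $D=\diag(D_a)$. Here $y=y(t,x)$ is the unique solution of $y=x+\beta^2\Theta M$. Define
\[
\hat\Psi(t,x)=\sum_a\Phi(\pi_{aa},y_a)-\frac{\beta^2}2M^{\mathsf T}\Theta M .
\]
Differentiation gives
\[
\nabla\hat\Psi=M,\qquad\nabla^2\hat\Psi=(\Id-\beta^2D\Theta)^{-1}D,\qquad\partial_t\hat\Psi=-\frac{\beta^2}2\ip{\dot\pi,D+mMM^{\mathsf T}}.
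\]
So $\hat\Psi$ agrees with $\Psi$ at $t_1$, and it satisfies the equation for $\Psi$ up to the residual
\[
r=\frac{\beta^2}2\ip{\dot\pi,\nabla^2\hat\Psi-D}=\frac{\beta^2}2\ip{\dot\pi,\ \beta^2D\Theta D+\beta^4D\Theta D\Theta D}+O(\tau^3).
\]
Since $\nabla r=O(\tau)$, we have $\nabla(\Psi-\hat\Psi)=O(\tau^2)$. It\^o's formula along $dx=\beta^2m\dot\pi M\,dt+\beta\dot\pi^{1/2}dB$ now gives $(\Psi-\hat\Psi)(t_0,\cdot)=\E\int r\,dt+O(\tau^5)$.

At time $t_0$ and $x=z\one$, \eqref{eq:kernel} gives $y=x+O(\tau^2)$ and
\[
\hat\Psi=3\Phi(q-h,z)+\frac{\beta^2}2\Phi_x(q-h,z)^2\,\one^{\mathsf T}\Theta(t_0)\one+O(\tau^4).
\]
Thus $\Psi(t_0,z\one)-3\Phi(q-h,z)=O(\tau^2)$. Up to $O(\tau^4)$, the rest of the trunk averages this difference over $z=X_{q-h}$. On the other hand, the correction exceeds three times that of $\cP(\alpha)$ by
\[
-\frac{\beta^2}2\int\ip{\dot\Theta,\pi}=\frac{\beta^2}2\Big((q-h)\one^{\mathsf T}\Theta(t_0)\one+\int\ip{\Theta,\dot\pi}\Big).
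\]
The boundary terms cancel because $\gamma(q-h)=q-h$. Starting the diffusion from $X_{q-h}\one$, we obtain
\begin{equation}\label{eq:G}
\mathcal G=\frac{\beta^2}2\int_{t_0}^{t_1}\Big(\sum_{a,b}\Theta_{ab}\dot\pi_{ab}(\beta^2\E D_aD_b-1)+\beta^4\E\ip{\dot\pi,D\Theta D\Theta D}\Big)dt+O(\tau^4).
\end{equation}

\emph{Step 3: the moments.} Along this diffusion,
\[
dy_a=\beta^2\alpha(\pi_{aa})\dot\pi_{aa}M_a\,dt+\beta(\dot\pi^{1/2}dB)_a+\beta^2(\Theta\,dM)_a .
\]
The last term has coefficients $O(\tau)$. Without it, $y_a$ is the Parisi diffusion run on the clock $\pi_{aa}$. Expectations of smooth bounded functions move by $O(\tau)$ during $[t_0,t_1]$. In particular $\E D_aD_bD_c=\E D_q^3+O(\tau)$. Let $d_{ab}=\pi_{aa}+\pi_{bb}-2\pi_{ab}$. By \eqref{eq:ito} and \eqref{eq:marginal},
\[
\frac d{dt}\E D_aD_b=-\beta^2\alpha(q)\E[D_q^3]\,\dot d_{ab}+O(\tau).
\]
At $t_0$ we have $d_{ab}=0$ and $\beta^2\E D_aD_b=1+O(\tau^2)$. Substituting in \eqref{eq:G} gives the expansion in \eqref{eq:cubic}, with
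\[
S=\int_{t_0}^{t_1}\Big(\ip{\dot\pi,\bar\Theta^2}-\sum_{a,b}\bar\Theta_{ab}\dot\pi_{ab}d_{ab}\Big)dt .
\]

\emph{Step 4: evaluation of $S$.} Let $A=\pi-q\one\one^{\mathsf T}$ and $L=\diag(A_{aa})-\bar\Theta$, so that $\dot L=\bar m\dot A$. Write $\Sigma(A)=\sum A_{ab}^3$. On each stretch, the integrand is the derivative of
\[
\frac{\Tr L^3}{3\bar m}-\sum_{a,b}L_{ab}A_{ab}^2+\frac{\bar m}3\Sigma(A)+\frac13\sum_aA_{aa}^3 .
\]
Put $e=\kappa\eta$. Let the subscripts 1 and 2 denote the ends of the first two stretches, and let $L_0$ be the constant value of $L-A/3$ on the first. Then
\begin{gather*}
A_1=\kappa[\one]+e\,uu^{\mathsf T},\qquad A_2=A_1+\tau ww^{\mathsf T},\qquad
L_0=(\tfrac\tau2+\tfrac{2e}3)uu^{\mathsf T}+\tfrac{2\kappa}3[w-2e_3],\\
L_1=(\tfrac\tau2+e)uu^{\mathsf T}+\kappa[w-e_3],\qquad L_2=L_1+\tfrac\tau2ww^{\mathsf T}.
\end{gather*}
The antiderivative equals $\Tr L_0^3$ at $t_0$, because $L_0\one=0$. It equals $2\tau^3/3$ at $t_1$. Accounting for the two changes of $\bar m$,
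\[
3S=\Tr L_1^3+\Tr L_2^3-3\Tr L_0^3-\tfrac16\Sigma(A_1)-\tfrac12\Sigma(A_2)+2\tau^3 .
\]
The terms are
\begin{gather*}
\Tr L_1^3=(\tau+2e)^3+18(\tau+2e)\kappa^2,\qquad\Tr L_2^3=\Tr L_1^3+\tau^3+12\tau\kappa^2,\\
\Tr L_0^3=(\tau+\tfrac43e)^3+16(\tau+\tfrac43e)\kappa^2,\\
\Sigma(A_1)=24e\kappa^2,\qquad\Sigma(A_2)=4\tau^3+12\tau e^2+24(\tau+e)\kappa^2 .
\end{gather*}
Hence $3S=-12\tau\kappa^2-8e\kappa^2+2\tau e^2+\frac{80}9e^3$. Since $e\le\kappa/8\le\tau/16$, we get $S\le-3\tau\kappa^2$.
\end{proof}

\section{Violations of Arbitrary Size}\label{sec:large}

\subsection{The top of the support}
\begin{lem}\label{lem:pair}
A pair of replicas with overlap $r\ge q_*$ has cost at least $c(r-q_*)^4$.
\end{lem}
\begin{proof}
Following Talagrand \cite[Chapter 14]{Tal}, use the two-replica tree trial branching at $r$, with terminal term $\lambda(s_1s_2-r)$. At $\lambda=0$ the value is $2P$ and its derivative in $\lambda$ is $\gamma(r)-r$. The second derivative is at most $1$ for all $\lambda$. The cost is thus at least $(r-\gamma(r))^2/2$, and Lemma \ref{lem:gamma} applies.
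\end{proof}

The next lemma says that two replicas with overlap near $q_*$ look alike to any third. Its proof uses pinning, as in \cite{Mon08}.

\begin{lem}\label{lem:top}
If a triangle has $I(Q)\le\eps$, then $(Q_{13}-Q_{23})^2\le2(q_*-Q_{12})+C\eps^{1/8}$.
\end{lem}
\begin{proof}
We may assume that $\theta=\sqrt\eps$ is small and positive. Let $\nu$ be $G_N^{\otimes3}$ conditioned on $\|R-Q\|\le\theta$. With probability tending to one,
\[
\nu\le e^{2\eps N}G_N^{\otimes3}\qquad\text{and}\qquad G_N^{\otimes2}(R_{12}\ge q_*+C\theta^{1/4})\le e^{-9\theta N}.
\]
The second bound comes from Lemma \ref{lem:pair} and \eqref{eq:ld}. Fix such a disorder.

Reveal the three spins at each of $\lceil\theta N\rceil$ sites, taken in random order, and apply the chain rule for relative entropy. This yields a set $S$ of at most $\theta N$ sites with the following property. Given the spins on $S$, the relative entropy between the laws of site $i$ under $\nu$ and under $G_N^{\otimes3}$ is at most $2\theta$, on average over $i\notin S$ and over $\nu$.

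Let $\bm^a$ be the barycenter of $G_N$ conditioned to agree with $\sigma^a$ on $S$. The replicas are conditionally independent under $G_N^{\otimes3}$, so Pinsker's inequality gives
\[
\nu(\bm^a\cdot\bm^b)=Q_{ab}+O(\sqrt\theta)\qquad(a\ne b).
\]
The cylinders over $S$ of Gibbs mass below $e^{-4\theta N}$ have total mass at most $e^{-3\theta N}$. So $\sigma^a$ lies in one of them with $\nu$-probability $o(1)$. In any other cylinder, $|\bm^a|^2$ is the conditional mean of $R_{12}$, and so is at most $q_*+C\theta^{1/4}+o(1)$. Now apply the Cauchy--Schwarz inequality to $\nu((\bm^1-\bm^2)\cdot\bm^3)$.
\end{proof}

\subsection{Adding relatives at every level}
We first quantify the strict convexity of $\cP$ proved in \cite{AC}.

\begin{lem}\label{lem:gap}
If $\zeta$ gives no mass to a subinterval of $[0,q_*]$ of length $\eta$, then $\cP(\zeta)\ge P+c\eta^{10}$.
\end{lem}
\begin{proof}
Use the control $M$ in \eqref{eq:control}. The terminal point is $X_1+Y$, where
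\[
Y=\beta^2\int_0^1(\zeta-\alpha)M\,ds=\beta^2\int_0^1A\,dM,\qquad A(s)=\int_s^1(\zeta-\alpha).
\]
Since $|Y|\le\beta^2$, Taylor's formula for $\log\cosh$ gives
\[
\cP(\zeta)-P\ge\frac{\beta^2}2\int_0^1(\zeta-\alpha)(\gamma(s)-s)\,ds+c\,\E[Y^2\sech^2X_1].
\]
The integral is nonnegative by Lemma \ref{lem:gamma}. The expectation is at least $(\E|Y|)^2/\E\cosh^2X_1\ge c(\E Y^2)^2$. On the empty interval we have $A''=\alpha'\ge c$, so $\E Y^2\ge\beta^4\int_0^{q_*}A^2\ge c\eta^5$.
\end{proof}

We represent a matrix of finite cost as the Gram matrix of a family of unit vectors, and speak of the cost of the family.

\begin{prop}\label{prop:chain}
Let $Q$ be $n\times n$ with $I(Q)\le\eps$, and suppose that $0<n^2\sqrt\eps\le c\eta^{10}$ and $\eta\le c$. Then there are levels $s_1<\dots<s_k\le q_*-\eta/4$, with $k\le C/\eta$, that cut $[0,q_*]$ into pieces of length at most $\eta$. Moreover, there is a family $\sigma^1,\dots,\sigma^n,\xi_1,\dots,\xi_k$ of cost at most $C\sqrt\eps$ such that
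\[
|\sigma^a\cdot\sigma^b-Q_{ab}|\le3\sqrt\eps,\qquad\sigma^1\cdot\xi_i=s_i,\qquad\xi_i\cdot\xi_j=s_i\wedge s_j\quad(i\ne j).
\]
\end{prop}

We call $(\xi_i)$ a \emph{chain} for $\sigma^1$.

\begin{proof}
We tilt the Gibbs measure slightly toward configurations that can be completed to a copy of $Q$. Let $\lambda=\sqrt\eps$ and
\[
W_N(\sigma^1)=\int e^{-N\|R-Q\|}\,dG_N^{\otimes(n-1)}(\sigma^2,\dots,\sigma^n),\qquad\tilde Z_N=\sum_\sigma e^{H_N(\sigma)}W_N(\sigma)^\lambda .
\]
Since $W_N\le W_N^\lambda\le1$, we have $\tilde Z_N\le Z_N$. With probability tending to one, also $\tilde Z_N\ge e^{-N(\eps+o(1))}Z_N$.

Apply the Aizenman--Sims--Starr scheme to $\tilde Z_N$, as in \cite[Sections 3.2, 3.5, 3.6]{PanBook}. That is, add to the exponent the usual independent mixed $p$-spin perturbation, of strength $N^{3/8}$, leaving $W_N$ unchanged. Then compare the sizes $N$ and $N+1$ with the system built from $H_N'=\sqrt{N/(N+1)}\,H_N$. Let $W_N'$ be the tilt of this system, and $\nu_N$ its tilted and perturbed Gibbs measure. The tilt affects two points of the scheme.

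First, the Ghirlanda--Guerra identities require concentration of the log partition function. This still holds, as it is a $Cn\sqrt N$-Lipschitz function of the Gaussians.

Second, the tilt depends on the size of the system. Up to an additive term that does not depend on the spins, $H_{N+1}(\sigma,s)=H_N'(\sigma)+s\,z(\sigma)$. Here $z$ is an independent Gaussian field of bounded variance. Let $\omega=\log(W_{N+1}(\sigma,s)/W_N'(\sigma))$. Adding a site changes $N\|R-Q\|$ by at most 2. So, up to a bounded factor, $e^\omega$ is a ratio of two averages of $\prod_{a\ge2}\cosh z(\sigma^a)$ under probability measures independent of $z$. Jensen's inequality gives $\E_ze^{\pm2\omega}\le e^{Cn^2}$. The convex function
\[
t\mapsto\E\log\nu_N\Big(\sum_{s=\pm1}e^{sz+t\omega}\Big)
\]
is therefore bounded in absolute value by $Cn^2$ on $[-1,1]$. Its values at $0$ and $\lambda$ thus differ by at most $Cn^2\lambda$. The same reasoning applies at size $N$, since $H_N$ has the law of $H_N'$ plus an independent Gaussian field of bounded variance. Hence the increment of the free energy is the usual cavity functional of $\nu_N$, up to $Cn^2\lambda+o(1)$.

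The scheme now provides a subsequence, and perturbation parameters, along which the overlap array of $\nu_N$ converges to an array satisfying the Ghirlanda--Guerra identities. Its overlap law $\zeta$ obeys $\cP(\zeta)\le P+Cn^2\lambda$. By Lemma \ref{lem:gap}, the support of $\zeta$ meets every subinterval of $[0,q_*]$ of length $\eta/4$. Choose the $s_i$ in this support.

By the identities, the conditional law of $R_{1,j+1}$ given the overlaps of the first $j$ replicas dominates $\zeta/j$. The limit is also ultrametric \cite{PanUlt}. So for each $\rho>0$, samples $\sigma^1,\xi_1,\dots,\xi_k$ from $\nu_N$ have the required overlaps up to $\rho$, with probability bounded away from zero.

With probability tending to one, the perturbation and $H_N'-H_N$ are uniformly $o(N)$. Then
\[
\nu_N\le e^{N(\eps+o(1))}W_N^\lambda\,G_N .
\]
It follows that $W_N(\sigma^1)\ge e^{-2\lambda N}$ with $\nu_N$-probability tending to one. For such $\sigma^1$, the completions with $\|R-Q\|\le3\lambda$ have Gibbs mass at least $e^{-2\lambda N}-e^{-3\lambda N}$. The desired $(n+k)$-tuples, with tolerance $\rho$, thus have Gibbs mass at least $e^{-N((k+1)\eps+2\lambda+o(1))}$, with probability bounded away from zero. Apply (LD), and let $\rho\to0$ using lower semicontinuity.
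\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}
Let $Q$ be in standard position, let $\theta>0$ be small, and put $\eta=\theta^{44}$. It suffices to show that
\begin{equation}\label{eq:goal}
I(Q)\le\eta^{50}\quad\Longrightarrow\quad\delta(Q)\le C\sqrt\theta .
\end{equation}
If $Q_{12}\ge q_*-6\theta$, this follows from Lemma \ref{lem:top}. Assume then that $Q_{12}<q_*-6\theta$.

Apply Proposition \ref{prop:chain} to replica 1. Then apply it to replica 2 in the enlarged family, which has $n\le C/\eta$ members and cost at most $C\eta^{25}$. We obtain a family of cost at most $\eta^{12}$ consisting of $\sigma^1,\sigma^2,\sigma^3$ and chains for both $\sigma^1$ and $\sigma^2$. All prescribed overlaps hold up to $\eta^{12}$. Every triple from this family has cost at most $\eta^{12}$.

\begin{lem}\label{lem:transport}
Let $(\xi_i)$ be the chain of $\sigma\in\{\sigma^1,\sigma^2\}$. Let $y\ne\sigma$ be a member of the family outside this chain, and put $r=\sigma\cdot y$. Then $|\xi_i\cdot y-r|\le\theta$ for all but at most $2\eta^{-1/2}$ of the indices with $s_i\ge|r|+2\theta$.
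\end{lem}
\begin{proof}
Let $r_i=\xi_i\cdot y$ and $\Gamma=(s_i\wedge s_j)$. The Gram matrix of the chain is at most $\Gamma+2\,\Id$, and it dominates $(r_ir_j)$. Thus $(r_i)=\Gamma^{1/2}v+\sqrt2\,v'$ for some vectors $v,v'$ of Euclidean norm at most one. In other words, $r_i=b_i+n_i$ with
\[
|b_i-b_j|\le|s_i-s_j|^{1/2},\qquad\sum_in_i^2\le2 .
\]
Discard the indices with $|n_i|>\eta^{1/4}$. There are at most $2\eta^{-1/2}$ of them. Consecutive remaining levels differ by at most $3\eta^{1/2}$, so the corresponding $r_i$ differ by at most $4\eta^{1/4}=4\theta^{11}$. By Lemma \ref{lem:top}, the highest remaining index also has $|r_i-r|\le4\theta^{11}$.

Run through the remaining indices from the top. Suppose that $r_i$ leaves $[r-\theta,r+\theta]$ while $s_i\ge|r|+2\theta$. Before doing so, it crosses a subinterval of length $\theta/4$ that is disjoint from $(-\theta/8,\theta/8)$. Two values $r_i,r_j$ in this subinterval differ by an amount in $[\theta^{10},2\theta^{10}]$. The triple $(\xi_i,\xi_j,\pm y)$ then satisfies the hypotheses of Proposition \ref{prop:generic}, with $q\ge\theta/8$ and $\tau\ge\theta/2$. Its cost is at least $c\theta^{26}>\eta^{12}$, a contradiction.
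\end{proof}

For $a=1,2$, let $\bar\xi^a$ be the average of the members of the chain of $\sigma^a$ with levels in $[Q_{12}+4\theta,Q_{12}+5\theta]$. There are at least $\theta/(2\eta)$ such members, so the exceptions in Lemma \ref{lem:transport} form a fraction $o(\theta)$ of them. Therefore
\[
|\bar\xi^a|^2\le Q_{12}+6\theta,\qquad|\bar\xi^a\cdot\sigma^3-Q_{a3}|\le2\theta .
\]
By the lemma, all but a fraction $o(\theta)$ of the terms $y$ of $\bar\xi^1$ satisfy $|y\cdot\sigma^2-Q_{12}|\le\theta+\eta^{12}$. For each such $y$, the lemma applied to the second chain gives $\bar\xi^2\cdot y\ge Q_{12}-3\theta$. Hence $\bar\xi^1\cdot\bar\xi^2\ge Q_{12}-4\theta$, and so $|\bar\xi^1-\bar\xi^2|^2\le20\theta$. We conclude that
\[
\delta(Q)\le|(\bar\xi^1-\bar\xi^2)\cdot\sigma^3|+4\theta\le C\sqrt\theta .
\]
This proves \eqref{eq:goal}, and with it the theorem for $K=4400$. \qed

\section{The Exact Order of the Cost}\label{sec:upper}

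\subsection{Two tools for constructing replicas}
Write $H_N(x)=\frac{\beta N}2\,x\cdot\mathsf Gx$, where $\mathsf G$ is a GOE matrix. The first tool is a form of Bolthausen's conditioning argument \cite{Bol}.

\begin{lem}\label{lem:amp}
Let $g_1,\dots,g_k$ be independent standard Gaussians, and let $\omega$ be an independent random vector. Let $v_1,\dots,v_k$ be orthonormal in $L^2$, with $v_j$ a function of $(\omega,g_1,\dots,g_{j-1})$. Let $\iota$ be the linear isometry with $\iota v_j=g_j$. Then there are random vectors $\mathbf v_j\in\R^N$ whose joint empirical law converges in $W_2$ to the law of $(v_j)$, and such that
\[
\frac1NH_N\Big(\sum c_j\mathbf v_j\Big)\to\beta\,\E[v\,\iota v]\qquad\text{for every }v=\sum c_jv_j .
\]
Both limits hold in probability.
\end{lem}
\begin{proof}
Define $\mathbf v_j$ by applying $v_j$ coordinatewise to independent copies of $\omega$ and to $\mathbf g_1,\dots,\mathbf g_{j-1}$. Given $\mathsf G\mathbf v_i$ for $i<j$, the compression of $\mathsf G$ to the orthogonal complement of these $\mathbf v_i$ is a fresh GOE matrix. Hence
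\[
\mathsf G\mathbf v_j=\mathbf g_j+\sum_{i<j}(\mathbf v_j\cdot\mathsf G\mathbf v_i)\mathbf v_i+o(1)
\]
in normalized norm, for a standard Gaussian vector $\mathbf g_j$ independent of the past. The law of large numbers gives the convergence of the empirical law, and also $\mathbf v_i\cdot\mathsf G\mathbf v_j\to\E[g_iv_j+g_jv_i]$.
\end{proof}

The second tool is the generalized TAP correction. For $\bm\in[-1,1]^N$, let $B_\ell(\bm,e)$ be the set of $\ell$-tuples in $\Sigma_N$ such that all $\sigma^i\cdot\bm$, and all $\sigma^i\cdot\sigma^j$ with $i\ne j$, are within $e$ of $|\bm|^2$. For a law $\mu$ on $[-1,1]$ with second moment $r$, set
\[
\TAP(\mu)=\inf_\zeta\Big(\int\inf_x\big(\Phi_\zeta(r,x)-ax\big)\,d\mu(a)-\frac{\beta^2}2\int_r^1s\zeta(s)\,ds\Big).
\]

\begin{fact}[\cite{CPS}]\label{fact:tap}
The functional $\TAP$ is weakly continuous. Fix $t>0$, and let $e$ be small enough and $\ell$ large enough. With probability tending to one, every $\bm\in[-1,1]^N$, with empirical law $\mu_{\bm}$, satisfies
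\[
\Big|\frac1{\ell N}\log\sum_{B_\ell(\bm,e)}e^{\sum_iH_N(\sigma^i)}-\frac{H_N(\bm)}N-\TAP(\mu_{\bm})\Big|<t .
\]
\end{fact}

We need the following bound for $r\le q_*$:
\begin{equation}\label{eq:tap}
\TAP(\mathrm{Law}(M_r))\ge P-\beta^2\int_0^r\E D_s\,ds .
\end{equation}
To prove it, use the control $M$ in \eqref{eq:control}, and bound $\log2\cosh$ below by its tangent at $X_1$. This gives
\[
\Phi_\zeta(r,x)-M_rx\ge\Phi(r,X_r)-M_rX_r+\frac{\beta^2}2\E\Big[\int_r^1(\zeta-\alpha)M_s^2\,ds\,\Big|\,X_r\Big].
\]
By It\^o's formula, $\E[\Phi(r,X_r)-M_rX_r]=\Phi(0,0)-\frac{\beta^2}2\int_0^rs\alpha\,ds-\beta^2\int_0^r\E D_s\,ds$. Lemma \ref{lem:gamma} now yields \eqref{eq:tap}.

\subsection{Proof of Theorem \ref{thm:sharp}}
We begin with the lower bound. In the notation of Section \ref{sec:small}, we have $\delta\le2\tau$ and $\tau\le T\le2\tau$. If $\tau\le\tau_0$, use Proposition \ref{prop:equi}. If $\tau>\tau_0$ and $\delta$ is small, use Proposition \ref{prop:generic}. Otherwise $\delta$ is bounded below, and Theorem \ref{thm:global} applies.

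For the upper bound we adapt the incremental constructions of Subag \cite{Sub} and Montanari \cite{Mon19}. By lower semicontinuity we may assume that $T>0$. Now write $q=Q_{23}$ and $p=Q_{12}$. Consider three Parisi diffusions $X^a$, driven by Brownian motions $B^a$. All three Brownian motions agree on $[0,q]$, and $B^1,B^2$ agree on $[q,p]$. The increments of $B^1$ and $B^3$ have correlation $\eta$ on $[p,r]$, where $r=p+h$. All other increments are independent.

Since $D_s>0$, there is $c_0>0$ such that $\beta^2\E D_s^1D_s^3\ge c_0$ for any coupling and any $s$. Take $h=\min(2T/c_0,\eps)$ and $\delta_0=c_0\eps/2$. By \eqref{eq:ito},
\[
\E M_r^1M_r^2=p,\qquad\E M_r^2M_r^3=q,\qquad\E M_r^1M_r^3=q+\int_p^r\chi_s\,ds,\qquad\chi_s=\eta\beta^2\E D_s^1D_s^3 .
\]
By continuity there is $\eta\le\delta/(c_0h)\le1/2$ for which these are the entries of $Q$. By \eqref{eq:marginal},
\[
0\le\eta-\chi_s=\tfrac12\eta\beta^2\E(D_s^1-D_s^3)^2\le C\eta T .
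\]

We realize an Euler scheme for these diffusions in the setting of Lemma \ref{lem:amp}. Its martingale increments are $\Delta_k^a=\beta\Phi_{xx}(t_k,X_k^a)\Delta B_k^a$, and the $v_j$ are obtained by orthonormalizing them in order. The vector $Y_k=\iota\Delta_{k-1}$ is Gaussian, is independent of the past, and has the covariance of $\Delta_{k-1}$. We set
\[
\Delta B_k=(\Cov\Delta B_k)^{1/2}(\Cov Y_k)^{-1/2}Y_k ,
\]
where $\Cov\Delta B_k$ is the covariance prescribed above. The two matrices commute and have the same range, on which the inverse is taken. The three steps starting at $0$, $q$ and $p$ are exceptions, and there we draw $\Delta B_k$ from $\omega$.

For $v^a=\sum_k\Delta_k^a$ we have $\E[v^a\iota v^a]=\sum_k\beta\,\E\Phi_{xx}(t_k,X_k^a)\,\E[\Delta B_k^aY_k^a]$. As the mesh tends to zero, the last factor per unit time tends to $1$, except for $a\in\{1,3\}$ on $[p,r]$. There it tends to
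\[
\tfrac12\sqrt{(1+\eta)(1+\chi_s)}+\tfrac12\sqrt{(1-\eta)(1-\chi_s)}\ge1-C\eta^2T^2 .
\]
The total loss is at most $Ch\eta^2T^2\le C\delta^2T$. Now project the resulting vectors onto $[-1,1]^N$. This moves them by a distance that vanishes with the mesh, and $\mathsf G$ has bounded norm. Using \eqref{eq:tap}, we obtain for any $\rho>0$, with probability tending to one, vectors $\bm^1,\bm^2,\bm^3$ with
\[
|\bm^a\cdot\bm^b-Q_{ab}|\le\rho\quad(a\ne b),\qquad\frac{H_N(\bm^a)}N+\TAP(\mu_{\bm^a})\ge P-C\delta^2T-\rho .
\]

Take tuples $(\sigma^{a,i})_{i\le\ell}\in B_\ell(\bm^a,e)$ for $a=1,2,3$. For fixed $a$, the vectors $\sigma^{a,i}-\bm^a$ have mutual inner products at most $3e$ in absolute value. So $\sum_i((\sigma^{a,i}-\bm^a)\cdot y)^2\le4+3e\ell$ whenever $|y|\le1$. It follows that the mean square of $\sigma^{a,i}\cdot\sigma^{b,j}-\bm^a\cdot\bm^b$ over $i,j$ is at most $C(e+1/\ell)$.

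For small $e$ and large $\ell$, a random matching then shows that the tuples split into $\ell$ triples, all but $\rho\ell$ of which satisfy $\|R-Q\|\le2\rho$. Consequently
\[
\prod_{a\le3}\ \sum_{B_\ell(\bm^a,e)}e^{\sum_iH_N(\sigma^i)}\le C_\ell\,Z_N(Q,2\rho)^{(1-\rho)\ell}Z_N^{3\rho\ell}.
\]
Take logarithms, and apply Fact \ref{fact:tap} with $t=\rho$ together with Gaussian concentration. Letting $\rho\to0$ gives $I(Q)\le C\delta^2T$. \qed

\section{Proofs of the Applications}\label{sec:finite}

\subsection{Proof of Corollary \ref{cor:strong}}
Let $t\in(0,1]$. If $I(Q)\ge t$, then \eqref{eq:ld} gives $\E G_N^{\otimes3}(R=Q)\le e^{-Nt/2}+Ce^{-cNt^2}$. The matrix $R$ takes at most $(N+1)^3$ values, so
\[
\E G_N^{\otimes3}(I(R)\ge t)\le CN^3e^{-cNt^2}.
\]
Now apply Theorems \ref{thm:global} and \ref{thm:sharp}. \qed

\subsection{Proof of Corollary \ref{cor:tree}}
We apply Gromov's tree approximation \cite{Gro} to a large sample. Draw $L=\lceil\exp(N^\vartheta)\rceil$ centers independently from $G_N$. For two distinct centers, let $U_0$ be the maximum, over paths of centers joining them, of the least absolute overlap along the path. Put $U_0=1$ on the diagonal. For $\sigma\in\Sigma_N$, let $c(\sigma)$ be a center that maximizes the absolute overlap with $\sigma$, and let $r(\sigma)$ be this maximum. Then
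\[
U_N(\sigma,\sigma')=r(\sigma)\wedge U_0(c(\sigma),c(\sigma'))\wedge r(\sigma')\quad(\sigma\ne\sigma'),\qquad U_N(\sigma,\sigma)=1,
\]
is a tree overlap.

Draw two further replicas $\sigma^1,\sigma^2$, and put $t=N^{-1/(3K)}$. By Corollary \ref{cor:strong}, all triples among the $L+2$ samples have defect less than $t$, except with probability $CL^3e^{-cN^{1/3}}$. On this event, replacing two consecutive steps of a path by one lowers the lesser of their absolute overlaps by at most $t$. Halving the path repeatedly gives
\[
|R_{12}|\ge U_N(\sigma^1,\sigma^2)-t\lceil\log_2(L+1)\rceil .
\]
By exchangeability, $r(\sigma^1)\wedge r(\sigma^2)\ge|R_{12}|$ except with probability $2/(L+1)$. In that case $|c(\sigma^1)\cdot c(\sigma^2)|\ge|R_{12}|-2t$, so $U_N(\sigma^1,\sigma^2)\ge|R_{12}|-2t$. Both errors are $o(N^{-\vartheta})$. Finally, for each disorder, choose the centers that minimize the Gibbs probability of failure. \qed

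\section*{Appendix}
\subsection*{Positivity of the density}
We prove \eqref{eq:density}. The corresponding statement at positive field is in \cite{L2}, and we follow its idea of comparing $\alpha'$ with the third derivative of $\gamma$ on an interval where the distribution function is constant.

We use the following from \cite[Section 1.1, Steps 2 and 3]{L1}. Suppose that $\zeta\equiv m>0$ near $s\in(0,1)$. Write $\phi=\Phi_\zeta(s,\cdot)$, and write the density of the corresponding diffusion at time $s$ as $e^{m\phi-V}$. Let $\varrho$ be the law of its absolute value, reweighted by $\phi_{xx}^2$. Put
\[
z=-\frac{\phi_{xxx}}{2\phi_{xx}},\qquad n=V_x+z-m\phi_x,\qquad F=2z^2-m\phi_{xx},\qquad k=n^2-n_x+z^2+z_x .
\]
For $x\ge0$ one has $z\ge m\phi_x$, $z_x\ge m\phi_{xx}$, $V_{xx}\ge\beta^{-2}$ and $V_{xxx}\le0$. Moreover, $f=\gamma_\zeta''/(2\beta^2\gamma_\zeta')$ satisfies
\[
\beta^{-2}f'-f\,\E_\varrho[z_x-m\phi_{xx}]\ge\tfrac12\Cov_\varrho(F,k).
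\]

The pointwise inequalities give $F_x\ge2m^2\phi_x\phi_{xx}$ and $k_x\ge2nn_x\ge2\beta^{-4}x$ for $x\ge0$. Hence
\[
\Cov_\varrho(F,k)\ge m^2\beta^{-4}\Cov_\varrho(\phi_x^2,x^2).
\]
Fix $t\in(0,q_*]$. Let $\zeta$ equal $m=\alpha(t-)$ on $[t,t+e)$ and $\alpha$ elsewhere. Take $s=t+e/2$ and let $e\to0$. The diffusions and the spatial derivatives of the solutions converge uniformly. By \eqref{eq:marginal}, $\gamma_\zeta'\to1$ and $\gamma_\zeta''\to0$. The coefficient of $f$ stays bounded, since $\phi_{xx}^2z_x$ is a polynomial in derivatives of $\phi$.

Now compare the derivative of $\gamma_\zeta''=\beta^4\E[\phi_{xxx}^2-2m\phi_{xx}^3]$ with the derivative of the last identity in \eqref{eq:marginal}. In the limit they differ only by the term containing $\alpha'$, so $\gamma_\zeta'''\to2\beta^4\alpha'(t-)\E D_t^3$. Therefore
\[
\alpha'(t-)\,\E D_t^3\ge\frac{m^2}{2\beta^4}\Cov_\varrho\big(\Phi_x(t,x)^2,x^2\big)>0 .
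\]

At the origin, \eqref{eq:marginal} gives $\alpha'(0)=\beta^2\Phi_{xxxx}(0,0)^2/(2D_0^3)$. On $x>0$, the function $\Phi_{xxx}$ solves a linear homogeneous parabolic equation with bounded coefficients. It vanishes at $x=0$ and has negative terminal data. Hopf's lemma gives $\Phi_{xxxx}(0,0)<0$. The density is thus positive on $[0,q_*]$. Since it is continuous, \eqref{eq:density} follows. \qed

\end{document}
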